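# Spreading speeds without translation invariance: monotone fronts homogenize in every ergodic medium in the plane, but not in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in two dimensions, monostable and ignition reaction–diffusion equations have a deterministic spreading speed in every direction, in every stationary ergodic medium. They also homogenize for arbitrary initial sets. No KPP, convexity, isotropy or mixing assumption is made. The proof rests on a general theorem for monotone growth systems, which also covers nonconvex geometric Hamilton–Jacobi equations. The dimension is sharp: for every $d\ge3$ we construct stationary ergodic monostable and ignition reactions for which a planar front has no speed.

## 1. Introduction

Weinberger [W1, W2] showed that monotone systems in homogeneous or periodic media have a spreading speed in every direction. Yi and Zhao [YZ] removed translation invariance for one-dimensional systems whose habitat is monotone in space and has translation-invariant limits at $\pm\infty$. We ask whether the comparison principle forces speeds to exist when the medium is only statistically homogeneous. The model case is
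$$u_t=\Delta u+f(x,u,\omega),\qquad x\in\mathbb R^d. \tag{1.1}$$

### Previous results

- **KPP reactions.** These are governed by their linearization, and they homogenize in stationary ergodic media [GF, LS, ZZ2].
- **Ignition reactions.** Speeds exist when $d=1$ [NR]. For $d\le3$, Lin and Zlatoš [LZ] proved homogenization if the Wulff shape has no corners, in particular in isotropic media. Corners do occur, even in periodic planar media [CLM, LZ]. Zhang and Zlatoš [ZZ1] removed this condition for media with finite range of dependence, or quantitatively close to such media.
- **Monostable non-KPP reactions.** For $d\ge2$, homogenization was known in periodic media for convex initial sets [AG, LZ], and [LZ] gives conditional results in random media. The recent study [GHR] of general initial sets in periodic media assumes the KPP condition in the monostable case.
- **Nonconvex Hamilton–Jacobi equations.** Positively homogeneous Hamiltonians homogenize under finite range of dependence [AC]. General nonconvex Hamiltonians homogenize in one dimension [ATY, KY] and can fail to in two [Zi, FS].

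To my knowledge, the existence of front speeds for (1.1) in general stationary ergodic media was open in every dimension $d\ge2$, for both ignition and monostable reactions.

### Hypotheses

The space $(\Omega,\mathbb P)$ carries an ergodic measure-preserving action $(\pi_z)_{z\in\mathbb Z^d}$. A random field is *stationary* if translating all its spatial arguments by $z$ has the same effect as replacing $\omega$ by $\pi_z\omega$. We usually suppress $\omega$.

The reaction $f$ is stationary and $M$-Lipschitz in $(x,u)$, with $M\ge1$, and it vanishes for $u\notin(0,1)$. We assume $f\ge f_0(u)$, where $f_0\in C^1[0,1]$ vanishes on $[0,\theta_0]\cup\{1\}$ and is positive on $(\theta_0,1)$, for some $\theta_0\in[0,1)$. We also assume one of the following.

**(M) Monostable.** $\theta_0=0$, $f_0'(0)>0$, and $f_u$ exists and is continuous in $u\in[0,1]$, uniformly in $(x,\omega)$.

**(I) Ignition.** For some $\theta_1>0$, $f=0$ when $u\le\theta_1$, and $f$ is nonincreasing in $u\in[1-\theta_1,1]$. Moreover, the reaction does not switch off once it has started: for every $\beta>0$,
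$$\inf\{f(x,u',\omega):\ f(x,u,\omega)\ge\beta,\ u\le u'\le1-\beta\}>0 .$$

A *Hamiltonian* will mean a Lipschitz, positively 1-homogeneous function $H:\mathbb R^2\to[0,\infty)$ that is positive away from $0$. For closed $A\neq\emptyset$, let $v_A$ be the nonnegative Lipschitz viscosity solution of
$$H(Dv)=1\ \text{ in }\mathbb R^2\setminus A,\qquad v=0\ \text{ on }A .$$
It is unique, because $z=1-e^{-v}$ is a bounded Lipschitz solution of $z+H(Dz)=1$ [CL]. We write $A_n/n\to A$ if $\operatorname{dist}(x,A_n/n)\to\operatorname{dist}(x,A)$ for all $x$.

### New results

**Theorem A.** *Let $d=2$ and assume (M) or (I). There are a deterministic Hamiltonian $H$ and radii $R_\theta$, for $\theta\in(\theta_0,1]$, such that almost surely the following holds.*

*Let $u_n$ solve (1.1) with $0\le u_n(0)\le1$, and suppose $u_n(0)\ge\theta$ on the $R_\theta$-neighbourhood of a set $A_n\subset\mathbb Z^2$. If $A_n/n\to A$ and $(\operatorname{supp}u_n(0))/n\to A$, then, locally uniformly,*
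$$u_n(nt,nx)\to1\ \text{ on }\{t>v_A(x)\},\qquad u_n(nt,nx)\to0\ \text{ on }\{0\le t<v_A(x)\}.$$
*In particular, the datum $\mathbf 1_{\{x\cdot e\le0\}}$ spreads with speed $H(e)$ for every unit vector $e$. Sufficiently large compactly supported data spread with the Freidlin–Gärtner shape $\bigcap_e\{x\cdot e<H(e)\}$.*

**Theorem B.** *For every $d\ge3$ and each of (M) and (I), there are a stationary ergodic reaction of that type, a unit vector $e$, and numbers $0<c_1<c_2$ with the following property. Almost surely, the solution with datum $\mathbf 1_{\{x\cdot e\le0\}}$ satisfies*
$$\liminf_{t\to\infty}u(t,cte)=0,\qquad \limsup_{t\to\infty}u(t,cte)=1\qquad\text{for all }c\in(c_1,c_2).$$

Theorem A comes from an abstract result. A *growth system* is a stationary family of delays $\tau(x,S)\in(0,\infty]$, indexed by $x\in\mathbb Z^2$ and finite nonempty $S\subset\mathbb Z^2$. Once all of $S$ is occupied, $x$ becomes occupied at most $\tau(x,S)$ later. Put $\operatorname{rad}(x,S)=\max_{y\in S}|x-y|$. For a constant $L\ge1$ we require:

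- **(G1)** $\tau(x,\{y\})\le L$ if $|x-y|=1$.
- **(G2)** $\tau(x,S)\ge L^{-1}\max\{1,\operatorname{rad}(x,S)\}$.
- **(G3)** The range $\rho(x)=\sup\{\operatorname{rad}(x,S):\tau(x,S)<\infty\}$ is almost surely finite and $o(|x|)$.

Define
$$FV(x)=\min_S\big[\tau(x,S)+\max_SV\big].$$
The arrival time $T_A\ge0$ from a set $A$ is determined by $T_A=0$ on $A$ and $T_A=FT_A$ off $A$. Examples include every stationary monotone growth automaton of bounded range in which occupied sites occupy their neighbours.

**Theorem C.** *Every growth system on $\mathbb Z^2$ has a deterministic Hamiltonian $H$ such that, almost surely, $T_{A_n}(\lfloor nx\rfloor)/n\to v_A(x)$ locally uniformly whenever $A_n/n\to A$.*

**Corollary D.** *Let $\mathcal H(x,p,\omega)$ be stationary on $\mathbb R^2$ and positively 1-homogeneous in $p$. Suppose that on $\{|p|=1\}$ it is uniformly Lipschitz in $(x,p)$ and lies between two positive constants. Let $m_A\ge0$ solve $\mathcal H(x,Dm_A)=1$ off $A$, with $m_A=0$ on $A$. Then the conclusion of Theorem C holds for $m_A$.*

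### Method

The directions that have a speed form a closed set. If this set has a gap, we build a convex and a concave corner from the two directions bounding it, and apply the subadditive ergodic theorem to each corner. If a corner is rounded off, the rounded part supplies a direction with a speed inside the gap. If neither is rounded off, the two corners trap a planar front between them and determine its speed. Dimension two enters because a corner is then a single point, so far from it only one face is visible.

Several ideas have precedents. Smooth points of a limit shape give front speeds in [LZ]. Filling gaps between good slopes appears in one-dimensional problems [BGRS, KY]. Rare long structures at many scales are the basis of Ziliotto's counterexample [Zi].

## 2. Tools for growth systems

Statements below hold almost surely. We write $V^{(n)}(x)=V(\lfloor nx\rfloor)/n$, and $B(x,r)$ is a closed ball. The subscript in $|\cdot|_1$ and $\operatorname{dist}_1$ refers to the $\ell^1$ norm.

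**Lemma 1 (comparison).** *Suppose $V\le FV$ and $W\ge FW$ on $G\subset\mathbb Z^2$, and $W$ is bounded below on $G$. For $x\in G$ there are $y'\in G$ and $y\notin G$ with $|y-y'|\le\rho(y')$ such that*
$$V(x)-W(x)\le V(y)-W(y),\qquad |x-z|\le L\,(W(x)-W(z))\ \text{ for }z=y',y .$$

*Proof.* Choose $S$ attaining $FW(x)$, and choose $x_1\in S$ maximizing $V$. With $\tau=\tau(x,S)$, we have $V(x)\le\tau+V(x_1)$, $W(x)\ge\tau+W(x_1)$ and $|x-x_1|\le L\tau$. Repeat from $x_1$. Each step lowers $W$ by at least $1/L$, so the path leaves $G$. Let $y'\to y$ be its last step. ∎

We refer to this as Lemma 1 for $(V,W)$ on $G$.

Given $g:\mathbb Z^2\to\mathbb R\cup\{\infty\}$ with $\{g\le0\}\ne\emptyset$, let $T=T[g]$ solve
$$T=g\ \text{ on }\{g\le0\},\qquad T=\max(FT,0)\ \text{ on }\{g>0\}.$$
Iterating this rule from $\min(g,0)$ gives an increasing sequence bounded by $L\operatorname{dist}_1(\cdot,\{g\le0\})$, so a solution exists. It satisfies $T\ge FT$ on $\{g>0\}$, $T=FT$ on $\{T>0\}$, and $T=\min(g,0)$ on $\{T\le0\}$. By (G1), $T$ is Lipschitz if $\min(g,0)$ is. There are two restart rules.

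**(R1)** If $t\ge0$ and $T[g]\le t+g'$ on $\{g'\le0\}$, then $T[g]\le t+T[g']$.

**(R2)** If $t>0$ and $T[g]\ge t+\min(g',0)$ everywhere, then $T[g]\ge t+T[g']$.

For (R1), use Lemma 1 for $(T[g],T[g'])$ on $\{T[g]>0,\ g'>0\}$. This also proves uniqueness. For (R2), use it for $(T[g'],T[g])$ on $\{T[g']>0\}$.

The function $T_A$ corresponds to $g=0$ on $A$ and $g=\infty$ elsewhere, and it satisfies $T_A\le FT_A$ everywhere. We have $L^{-1}\operatorname{dist}(\cdot,A)\le T_A\le L\operatorname{dist}_1(\cdot,A)$, and Lemma 1 gives
$$T_A(x)\le T_{A'}(x)+\max\{T_A(y):\ y\in A',\ |y-x|\le LT_{A'}(x)\}. \tag{2.1}$$

**Lemma 2.** *(a) A stationary Lipschitz field is $o(|x|)$.*

*(b) Let $X_n$ be stationary fields with $X_n(0)=O(n)$. Suppose that for each $K$, $|X_n(x)-X_n(y)|\le C|x-y|+o(n)$ uniformly on $B(0,Kn)$. Then $\limsup_nX_n^{(n)}(x)$ is a deterministic constant independent of $x\in\mathbb R^2$.*

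*Proof.* If $\mathbb P(E)>0$, the ergodic theorem on dilates of boxes gives $\operatorname{dist}(y,\{z:\pi_z\omega\in E\})=o(|y|)$. Taking $E=\{|X(0)|\le k\}$ proves (a).

In (b), the limsup $\alpha(x)$ is shift invariant, hence deterministic. Take
$$E=\{X_n^{(n)}(x)\le\alpha(x)+\varepsilon\ \text{ for all }n\ge n_0\}$$
with $n_0$ large. There are $z_n=n(x'-x)+o(n)$ with $\pi_{z_n}\omega\in E$, so $\alpha(x')\le\alpha(x)+\varepsilon$. Equicontinuity gives one null set for all $x$. ∎

**Lemma 3 (subadditivity).** *Let $m(x,y)$ be stationary and satisfy the triangle inequality. Suppose $m(x,y)\le C|x-y|+Z(x)$, where $Z\ge0$ is stationary and $Z(x)=o(|x|)$. Then $m(\lfloor nx\rfloor,\lfloor ny\rfloor)/n\to w(y-x)$ locally uniformly, where $w$ is deterministic, convex and positively 1-homogeneous.*

*Proof.* The triangle inequality gives $|m(x,y)|\le C|x-y|+Z(x)+Z(y)$. Fix $z\in\mathbb Z^2$. On the event $\{Z(0)\le k\}$, let $0=N_0<N_1<\cdots$ be the integers $n\ge0$ with $Z(nz)\le k$.

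The first-return map of $\pi_z$ preserves the measure on this event. By Kac's lemma $N_1$ is integrable, and hence so is $m(0,N_1z)$. The theorems of Kingman and Birkhoff show that $m(0,N_jz)/N_j$ converges and $N_{j+1}/N_j\to1$. Thus $m(0,nz)/n$ converges on $\{Z(0)\le k\}$ for every $k$, and so almost surely.

Apply Lemma 2(b) to $\pm m(x,x+nz)$. Then extend to rational $z$ by homogeneity and to real $z$ by equicontinuity. The triangle inequality makes $w$ convex. ∎

For $p\ne0$ let
$$\Theta_r(x,p)=T_{\{y:\ p\cdot(x-y)\ge r\}}(x).$$
By (2.1), for $p,p'$ in a compact subset of $\mathbb R^2\setminus\{0\}$,
$$|\Theta_r(x,p)-\Theta_{r'}(x',p')|\le C\,(1+|x-x'|+|r-r'|+r|p-p'|).$$
Lemma 2 therefore yields deterministic Hamiltonians $H_-\le H_+$, with bounds and Lipschitz constants depending only on $L$, such that for all $x\in\mathbb R^2$, $r>0$ and $p\ne0$,
$$\limsup_{n}\frac{\Theta_{rn}(\lfloor nx\rfloor,p)}{rn}=\frac1{H_-(p)},\qquad \liminf_{n}\frac{\Theta_{rn}(\lfloor nx\rfloor,p)}{rn}=\frac1{H_+(p)}. \tag{2.2}$$
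Call $p\neq0$ *regular* if $H_-(p)=H_+(p)$.

**Lemma 4.** *For $p\in\mathbb R^2$ there is $K=K(p)$ with the following property. Let $r\ge1$, $0<\varepsilon<1$, $B=B(x,Kr)$ and $P(y)=V(x)+p\cdot(y-x)$. Suppose $\rho\le\varepsilon r$ on $B$.*

*(a) If $p\ne0$, and $V\le FV$ and $V\le P+\varepsilon r$ on $B$, then $\Theta_r(x,p)\ge(1-\varepsilon)r$.*

*(b) If $V\ge P-\varepsilon r$ on $B$ and $V\ge FV$ on $B\cap\{V\le V(x)\}$, then $p\ne0$ and $\Theta_r(x,p)\le(1+\varepsilon+\varepsilon|p|)r$.*

*Proof.* Let $A=\{y:p\cdot(x-y)\ge r\}$.

(a) Use Lemma 1 for $(V,T_A)$ on $B\setminus A$. Since $|y-x|\le L\Theta_r\le Kr$, we have $y\in A$. Hence $V(x)-\Theta_r\le V(y)\le V(x)-r+\varepsilon r$.

(b) Use Lemma 1 for $(T_A,V)$ on $(B\cap\{V\le V(x)\})\setminus A$, replacing $T_A$ by $0$ if $p=0$. Then
$$|y'-x|\le L\,(p\cdot(x-y')+\varepsilon r)\le2Lr,$$
so $y\in B$ if $K\ge2L+1$. Also $V(y)\le V(x)$. Thus $y\in A$, which forces $p\ne0$, and $\Theta_r\le V(x)-V(y)\le r+|p|\varepsilon r+\varepsilon r$. ∎

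**Lemma 5.** *Let $O$ be open, let $V_n=FV_n$ on $nO\cap\mathbb Z^2$, and let $v$ be continuous on $O$.*

*(a) If $V_n^{(n)}\to v$ locally uniformly along the full sequence, then $H_-(Dv)=H_+(Dv)=1$ wherever $v$ is differentiable.*

*(b) If $H_-=H_+=H$, then convergence along a subsequence implies $H(Dv)=1$ in the viscosity sense.*

*Proof.* Let $p\ne0$ be a supergradient of $v$ at $x$. Given $\varepsilon$, Lemma 4(a) applies at $\lfloor nx\rfloor$ and scale $rn$, for small $r$ and large $n$. By (2.2), $H_+(p)\le1$. For a subgradient $p$, Lemma 4(b) similarly gives $p\ne0$ and $H_-(p)\ge1$. When $H_-=H_+$, a subsequence suffices for both conclusions. ∎

Exact stationary correctors need not be available. We use fronts forced to move slightly slower or faster than their natural speed.

**Lemma 6 (barriers).** *Let $H_\pm(\xi)=1$, $0<\kappa\ne1$ and $\zeta=\kappa\xi$. There is a stationary Lipschitz field $\chi$ such that $U(x)=\zeta\cdot x+\chi(x)$ satisfies*
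$$U=\max(FU,\zeta\cdot x)\ \text{ if }\kappa>1,\qquad U=\min(FU,\zeta\cdot x)\ \text{ if }\kappa<1 .$$

*Proof.* Iterate the equation from $U_0=\zeta\cdot x$. This gives a monotone sequence $U_j=\zeta\cdot x+\chi_j$. Each $\chi_j$ is stationary, and it is $o(|x|)$ by induction and (G3).

If $\kappa>1$, then $\zeta\cdot x\le U_j\le\max(FU_j,\zeta\cdot x)$. So $U_j$ is uniformly Lipschitz, and $U_j\le FU_j$ where $\chi_j>0$. If $\kappa<1$, then $\chi_j\le0$, and $U_j\ge FU_j$ where $\chi_j<0$.

Fix $\varepsilon$ with $1/\kappa\notin[1-\varepsilon,1+\varepsilon+\varepsilon|\zeta|]$, and let $K=K(\zeta)$. Let $x$ maximize $|\chi_j(x)|-\varepsilon|x|/K$, and put $h=|\chi_j(x)|$. Then $h\ge|\chi_j(0)|+\varepsilon|x|/K$. Set $r=\delta h$ for a small constant $\delta$.

On $B=B(x,Kr)$ we have $|\chi_j|\le h+\varepsilon r$. If $\kappa>1$, then $\chi_j>0$ on $B$. If $\kappa<1$, then $\chi_j<0$ on $B\cap\{U_j\le U_j(x)\}$. Since $|x|=O(r)$, Lemma 4 applies when $h$ is large. Its conclusion contradicts $\Theta_r(x,\zeta)/r\to1/\kappa$, which holds uniformly for $|x|=O(r)$ by (2.2).

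So $\sup_j|\chi_j(0)|<\infty$. By stationarity, $U_j$ converges everywhere to a solution, which is Lipschitz by (G1). ∎

## 3. Every direction in the plane is regular

**Proposition 7.** *Let $\xi_1,\xi_2$ be linearly independent with $H_\pm(\xi_i)=1$. Then the open cone $\mathcal C=\{p_1\xi_1+p_2\xi_2:\ p_1,p_2>0\}$ contains a regular vector.*

*Proof.* Suppose not. Use the coordinates $x_i=\xi_i\cdot x$ and order points coordinatewise. Let $q_*=(1,1)$, $\bar p=(\xi_1+\xi_2)/2$ and $P=\{x\in\mathbb Z^2:\bar p\cdot x\le0\}$. We will prove
$$\limsup_n T_P^{(n)}(q_*)\le\kappa\ \text{ for }\kappa>1,\qquad \liminf_n T_P^{(n)}(q_*)\ge\kappa\ \text{ for }0<\kappa<1. \tag{3.1}$$
By (2.2), this makes $\bar p\in\mathcal C$ regular, a contradiction.

Fix $\kappa$, and let $U_i=\kappa x_i+\chi_i$ be the barriers from Lemma 6. For $z\in\mathbb Z^2$ define
$$g_z=\max_i(U_i-\kappa z_i),\quad \bar g(x)=\kappa\max(x_1,x_2)\qquad\text{if }\kappa>1,$$
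$$g_z=\min_i(U_i-\kappa z_i),\quad \bar g(x)=\kappa\min(x_1,x_2)\qquad\text{if }\kappa<1 .$$
Put $T_z=T[g_z]$. The family $T_z(x)$ is stationary and uniformly Lipschitz in $x$. By Lemma 2(a), $g_{\lfloor nq\rfloor}^{(n)}\to\bar g(\cdot-q)$ locally uniformly. For a small constant $\varepsilon$, let
$$Z(z)=\sup_x\big[\varepsilon^{-1}(\rho+|\chi_1|+|\chi_2|)(x)-|x-z|\big]\ge1 .$$
This field is finite, stationary and Lipschitz, hence $o(|z|)$. The set $\{g_0\le0\}$ contains $\lfloor-CZ(0)q_*\rfloor$, so $|T_0(0)|\le CZ(0)$.

**Step 1: far from the corner.** We claim there is $K$ such that, for $|x|\ge Z(0)$,
$$\begin{aligned}
g_0(x)\le|x|/K\ &\Longrightarrow\ T_0(x)\le g_0(x)&&\text{if }\kappa>1,\\
T_0(x)\le|x|/K\ &\Longrightarrow\ T_0(x)\ge g_0(x)&&\text{if }\kappa<1.
\end{aligned}\tag{3.2}$$

On $B(x,|x|)$ we have $\rho+|\chi_1|+|\chi_2|\le3\varepsilon|x|$. Fix a small $\delta$, and then take $\varepsilon$ and $1/K$ much smaller than $\delta$. If $|g_0(x)|\le\delta|x|$, then one coordinate of $x$ is $O(\delta|x|)$ and the other has modulus comparable to $|x|$. So $U_1-U_2$ has constant sign on $B(x,\delta|x|)$, and
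$$g_0\equiv U_i\ \text{ on }B(x,\delta|x|)\ \text{ for one index }i. \tag{3.3}$$
Both claims in (3.2) are trivial if $g_0(x)\le0$, so assume $g_0(x)>0$.

If $\kappa>1$, we may assume $T_0(x)>0$. Take $i$ from (3.3), and use Lemma 1 for $(T_0,U_i)$ on $\{T_0>0,\ U_i>0\}$. The endpoint $y$ lies within $(L/K+3\varepsilon)|x|$ of $x$, and $T_0(y)\le g_0(y)=U_i(y)$. Hence $T_0(x)\le U_i(x)=g_0(x)$.

If $\kappa<1$, use Lemma 1 for $(U_i,T_0)$ on $\{g_0>0\}$. For either $i$, the endpoint lies within $(L/K+3\varepsilon)|x|$ of $x$ and has $g_0(y)\le0$. So $g_0(x)\le\delta|x|$, and we may take $i$ from (3.3). Then $g_0(x)-T_0(x)\le U_i(y)-T_0(y)=0$.

**Step 2: subadditivity.** The stationary quantity $m(z,z')=\sup_x(T_z-T_{z'})(x)$ satisfies the triangle inequality. We claim
$$m(0,z)\le C|z|+CZ(0).$$
Let $b=\sup|g_0-g_z|\le C|z|$. By (R1), it suffices to bound $T_0-g_z$ on $\{g_z\le0\}$. Where $g_0\le0$, this difference is at most $b$. At the other points, $0<g_0\le b$ and $g_z\ge-b$, so we need $T_0\le C(b+Z(0))$ there.

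If $\kappa>1$, this follows from (3.2) when $|x|\ge Kb+Z(0)$, and from the Lipschitz bound otherwise.

If $\kappa<1$, let $\psi(s)=s$ for $s\le0$ and $\psi(s)=L+Cs$ for $s>0$, with $C$ large. We check that $\psi(g_0)\ge F\psi(g_0)$ at any $x$ with $g_0(x)=U_i(x)>0$.

- If $U_i(x)=FU_i(x)$, use $g_0\le U_i$ and the fact that $\psi(s)-s$ is nondecreasing.
- If $U_i(x)=\kappa x_i$, some neighbour $y$ has $g_0(y)\le\kappa y_i\le g_0(x)-\kappa|\xi_i|/2$, and (G1) applies.

Lemma 1 for $(T_0,\psi(g_0))$ on $\{T_0>0\}$ now gives
$$T_0\le\psi(g_0). \tag{3.4}$$

This proves the claim, and Lemma 3 provides the limit $w$ of $m$.

From now on, $v$ is any locally uniform subsequential limit of $T_0^{(n)}$. Clearly $v=\bar g$ on $\{\bar g\le0\}$. Also $v>0$ on $\{\bar g>0\}$, because Lemma 1 for $(0,T_0)$ on $\{g_0>0\}$ gives $\operatorname{dist}(x,\{g_0\le0\})\le LT_0(x)+o(n)$ there when $|x|=O(n)$.

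**Step 3: the convex corner, $\kappa>1$.** Since $T_z=g_z$ on $\{g_z\le0\}$,
$$w(q)\ge v(y)-\bar g(y-q)\qquad\text{for all }y\le q. \tag{3.5}$$

*If $w(q)>\bar g(q)>0$, then equality holds in (3.5) for some $y\le q$.* To see this, let $z=\lfloor nq\rfloor$. By (R1),
$$m(0,z)\le\max\Big\{0,\ \sup_{\{g_z\le0\}}(T_0-g_z)\Big\}.$$
We have $g_0\le g_z+\bar g(z)$. So by (3.2), points with $|x|\ge K'n$ contribute at most $\bar g(z)$ to the supremum, if $K'$ is large. Near-maximizers therefore lie in $B(0,K'n)$, and a limit of their rescalings is the required $y$.

Take $q=(1,-s)$ with $s$ large. By (3.2), every $y\le q$ satisfies $v(y)\le\bar g(y)\le\bar g(y-q)+\kappa$. Hence $w(1,-s)\le\kappa$, and likewise $w(-s,1)\le\kappa$.

Suppose $w(q_*)>\kappa$. Let $q$ be a point of differentiability of $w$ near $q_*$, and write $p=Dw(q)=p_1\xi_1+p_2\xi_2$. Convexity and homogeneity give $p\cdot q=w(q)$ and $p\cdot x\le w(x)$ for all $x$. Therefore
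$$p_1+p_2>\kappa,\qquad p_1-sp_2\le\kappa,\qquad p_2-sp_1\le\kappa .$$
It follows that $p_1,p_2>0$, so $p\in\mathcal C$.

Let $y=q+h$ give equality in (3.5). Applying (3.5) at $q+th$ with the same $y$ gives $w(q+th)\ge w(q)+t\bar g(h)$ for $0\le t\le1$. Thus
$$p_1h_1+p_2h_2\ge\kappa\max(h_1,h_2).$$
Since $h\le0$, $p_i>0$ and $p_1+p_2>\kappa$, this forces $h=0$. So $v(q)=w(q)$.

By continuity, every subsequential limit $v$ equals $w>0$ on a fixed neighbourhood of $q_*$. The full sequence $T_0^{(n)}$ therefore converges there. Lemma 5(a) makes $p\in\mathcal C$ regular, a contradiction. Hence $v(q_*)\le w(q_*)\le\kappa$ for every $v$.

Finally, use Lemma 1 for $(T_P,T_0)$ on $\{g_0>0\}$, starting from $x=\lfloor nq_*\rfloor$. The endpoint satisfies $|y|=O(n)$, $g_0(y)\le0$ and $T_0(y)\ge T_0(y')-C\rho(y')\ge-o(n)$. Since $\{\bar g\le0\}\subset\{\bar p\cdot x\le0\}$, we have $T_P(y)=o(n)$. So $T_P(x)\le T_0(x)+o(n)$, which gives the first half of (3.1).

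**Step 4: the concave corner, $\kappa<1$.** Put $\bar g^-=\min(\bar g,0)$ and
$$\hat w(q)=-w(-q)=\lim_n\tfrac1n\inf_x\,(T_0-T_{\lfloor nq\rfloor})(x).$$
The function $\hat w$ is concave. Since $T_z\ge\min(g_z,0)$,
$$\hat w(q)\le v(y)-\bar g^-(y-q)\qquad\text{for all }y. \tag{3.6}$$

*If $\bar g(q)>0$ and $\hat w(q)<\bar g(q)$, then equality holds in (3.6) for some $y$.* Let $z=\lfloor nq\rfloor$ and $t_n=\inf(T_0-\min(g_z,0))$. We have $g_0\ge g_z+\bar g(z)$. So by (3.2), points with $|x|\ge K'n$ contribute at least $\bar g(z)$. Along the subsequence defining $v$,
$$\liminf\frac{t_n}n\ge\min\Big\{\bar g(q),\ \min_{|y|\le K'}\big[v(y)-\bar g^-(y-q)\big]\Big\}.$$
The bracket is positive if $\bar g(y)>0$, and it is at least $\bar g(y)-\bar g(y-q)\ge\bar g(q)$ otherwise. So $t_n>0$ for large $n$, and (R2) gives $\inf(T_0-T_z)\ge t_n$. The assertion follows.

Take $q=(1,s)$ with $s>1$ large. The right side of (3.6) is then at least $\kappa$ for all $y$. For $|y|\ge K$ this follows from (3.2), and for $|y|\le K$ it holds because $s$ is large. Hence $\hat w(1,s)\ge\kappa$, and likewise $\hat w(s,1)\ge\kappa$.

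Suppose $\hat w(q_*)<\kappa$. At a point of differentiability $q$ near $q_*$, the gradient $p$ satisfies
$$p_1+p_2<\kappa\le\min(p_1+sp_2,\ sp_1+p_2),$$
so $p\in\mathcal C$. If $y=q+h$ gives equality in (3.6), the segment argument of Step 3 yields
$$p_1h_1+p_2h_2\le\kappa\min(0,h_1,h_2).$$
This forces $h=0$. Thus every $v$ equals $\hat w$ near $q_*$, and $v>0$ there. Lemma 5(a) again gives a contradiction. Hence $v(q_*)\ge\hat w(q_*)\ge\kappa$.

Use Lemma 1 for $(T_0,T_P)$ on $\{T_0>0\}\setminus P$, starting from $x=\lfloor nq_*\rfloor$. The endpoint has $|y|=O(n)$, and either $T_0(y)\le0$ or $y\in P$. In the second case $g_0(y)\le o(n)$, so $T_0(y)\le o(n)$ by (3.4). Thus $T_0(x)\le T_P(x)+o(n)$, which completes (3.1). ∎

**Proof of Theorem C.** Lemma 3, applied to $T_{\{x\}}(y)$, gives a convex homogeneous limit $\mu\ge|\cdot|/L$. By Lemma 5(a), $D\mu(z)$ is regular wherever it exists, and $D\mu(z)\cdot z=\mu(z)$. So every open half-plane $\{p:p\cdot z>0\}$ contains a regular vector.

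The regular directions form a closed set. A nonregular vector would therefore lie in an open cone of nonregular vectors with opening less than $\pi$ and with regular edges. Proposition 7 excludes this, so $H_-=H_+=:H$.

If $A_n/n\to A$, the functions $T_{A_n}^{(n)}$ are precompact. By Lemma 5(b) and uniqueness, every limit is $v_A$. ∎

For $A=\{x\cdot e\le0\}$ we have $v_A=(x\cdot e)_+/H(e)$. Also
$$v_{\{0\}}(x)=\mu(x)=\max_e\frac{x\cdot e}{H(e)}.$$
Here $\ge$ follows by comparison with half-planes, and $\le$ follows from $\mu=D\mu\cdot x$ and $H(D\mu)=1$.

**Approximation principle.** Let $t_A$ be another family of arrival times. Suppose that for a sequence $\lambda\uparrow1$ there are growth systems with a common $L$, whose limits $v_A^\lambda$ satisfy
$$\lambda v^\lambda_A-o(1)\le t^{(n)}_{A_n}\le v_A^\lambda+o(1) \tag{3.7}$$
locally uniformly whenever $A_n/n\to A$. Then $v^\lambda_A$ and $t^{(n)}_{A_n}$ converge to the same limit. Taking half-planes shows that the Hamiltonians $H^\lambda$ converge to a Hamiltonian $H$. By stability of viscosity solutions, the common limit is $v_A$. The two formulas above also pass to the limit.

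**Proof of Corollary D.** We use three standard consequences of comparison and the finite domain of dependence for $u_t+\mathcal H(x,Du)=0$:

- $m_A$ is Lipschitz and comparable to $\operatorname{dist}(\cdot,A)$;
- $m_A\le m_{A'}+\sup_{A'}m_A$;
- if $m_A(x)\ge\ell$, then $m_{A'}(x)\le\ell$ for $A'=\{m_A\le m_A(x)-\ell\}\cap B(x,C\ell)$.

Fix $L$ large, then $\ell$ large. Set $\tau(x,S)=\max\{m_S(x),1,\operatorname{rad}(x,S)/L\}$ if $\operatorname{rad}(x,S)\le L\ell$, and $\tau=\infty$ otherwise. Then $m_A\le T_A$ by Lemma 1.

Let $S$ be the set of lattice points within distance $1$ of the set $A'$ in the third property. Then $\tau(x,S)\le\ell+C$ and $\max_Sm_A\le m_A(x)-\ell+C$. Induction gives
$$T_A\le\tfrac{\ell+C}{\ell-C}\,m_A+C'\ell,$$
so (3.7) holds as $\ell\to\infty$. ∎

## 4. Proof of Theorem A

A monostable solution is not determined by its occupied region, because exponentially small tails can drive the front. We control these tails by a growth system whose range adapts to the medium. This is why (G3) allows unbounded ranges.

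Let $a(x)=f_u(x,0)$, so $a=0$ under (I). Let $\square_y=y+[0,1]^2$, with indicator $\mathbf 1_y$. We use four standard facts.

**(S1)** [AW] For $\theta>\theta_0$ there is $R_\theta$ with the following property. A solution of $u_t=\Delta u+f_0(u)$ with values in $[0,1]$ that starts at or above $\theta$ on a ball of radius $R_\theta$ tends to $1$ uniformly on balls growing at a positive speed. Under (M), every nonzero solution does so.

**(S2)** There is a continuous, compactly supported $\varphi$ with $0\le\varphi<1$, $\varphi(0)>0$ and $\Delta\varphi+f_0(\varphi)\ge0$, to which (S1) applies (see [AW, ZZ1]).

**(S3)** Let $u\le1$ be a subsolution and $u'\ge0$ a supersolution, for times in $[0,t]$, on the cube of half-side $(M+1)t+s$ about $x$. If $u\le u'$ there at time $0$, then $u(t,x)\le u'(t,x)+2de^{-s}$. This follows by comparison with a sum of exponentials.

**(S4)** For each $\gamma>0$ and all small $\eta>0$,
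$$f(x,u+w)-f(x,u)\le(a(x)+\gamma)w$$
whenever $u,w\ge0$ and either $u+w\le2\eta$ or $u\ge1-\eta$. Under (M), this uses $f_u(x,1)\le0$.

For $S\subset\mathbb Z^2$, let $u_S$ be the solution with datum $\max_{y\in S}\varphi(\cdot-y)$. It is nondecreasing in time. Define
$$t_S(x)=\inf\{t\ge0:\ u_S(t)\ge\varphi(\cdot-x)\}.$$
Comparison gives
$$t_A(x)\le\sup_St_A+t_S(x). \tag{4.1}$$
Fix $L\ge2(M+2)$ such that $t_{\{y\}}(x)\le L$ for neighbours $x,y$.

The next lemma says that fronts have bounded width. For ignition reactions this is due to Zlatoš [Z]; we include a short planar proof.

**Lemma 8.** *For $\eta>0$ there is $C_\eta$ such that for all $S$, $x$ and $x'\in\square_x$:*

1. *$u_S(t,x')\ge1-\eta$ if $t\ge t_S(x)+C_\eta$;*
2. *$u_S(t,x')<\eta$ if $0\le t\le t_S(x)-C_\eta$;*
3. *$\partial_tu_S(t,x')\ge1/C_\eta$ if $t\ge C_\eta$ and $\eta\le u_S(t,x')\le1-\eta$.*

*Proof.* Part 1 follows from (S1). Under (M), so does part 2, using monotonicity in time and the gradient bound for $t\ge1$.

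Assume (I). We first show that
$$f(x',u_S(t,x'))\ge\beta\ \Longrightarrow\ t_S(x)\le t+C_\beta .$$
Harnack's inequality for $1-u_S$ gives $\eta_0>0$ such that $u_S\le1-\eta_0$ on $[2,t_S(x)]\times B(x,3)$. By (I), the gradient bound and monotonicity in time, the reaction stays above a positive constant on a fixed small disc during $[t+2,t_S(x)]$. The time integral of the planar heat kernel diverges, while $u_S\le1$. So this interval has bounded length.

With $\gamma=\beta/\theta_1$, it follows that
$$f(\cdot,u_S)\le\gamma u_S+M\sum_y\mathbf 1_y\,\mathbf 1_{\{t\ge t_S(y)-C_\beta\}} .$$
The initial datum is supported on squares with $t_S(y)\le C_\beta$, after enlarging $C_\beta$. Let $t\le t_S(x)-C_\beta-K$. In Duhamel's formula, each square $\square_y$ then acts for an elapsed time $s\le L|x-y|_1-K$. For small $\gamma$, the Gaussian bound gives
$$e^{\gamma s}e^{s\Delta}\mathbf 1_y\le Ce^{-|x-y|/C}\ \text{ on }\square_x\qquad\text{for }0\le s\le L|x-y|_1. \tag{4.2}$$
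Only squares with $|x-y|_1\ge K/L$ contribute, so the sum is below $\eta$ for large $K$. This proves part 2.

For part 3, parts 1 and 2 give $u_S(t-C,x')\le\eta/2$. Since $\partial_tu_S$ is bounded for times $\ge1$, we get $\partial_tu_S(s,x')\ge c>0$ at some $s\in[t-C,t-c]$. Apply Harnack's inequality to the nonnegative time difference quotients of $u_S$. ∎

Put
$$b(x,S)=\max\{t_S(x),\,1,\,\operatorname{rad}(x,S)/L\}.$$
Let $d_R(y,x)$ be the minimum of $\sum_i b(y_{i+1},\{y_i\})$ over lattice paths from $y$ to $x$ with steps of length at most $R$. Then $t_{\{y\}}(x)\le d_R(y,x)$ and $|x-y|/L\le d_R(y,x)\le L|x-y|_1$.

**Lemma 9 (tails).** *For $\varepsilon\in(0,1)$ there are $R\ge1$, $\gamma>0$, $C$, and a stationary field $0\le r(x)=o(|x|)$ such that $E(s)=e^{s(\Delta+a+\gamma)}$ satisfies*
$$E(s)\mathbf 1_y\le Ce^{-|x-y|/C}\ \text{ on }\square_x\qquad\text{whenever }0\le s\le(1-\varepsilon)d_R(y,x)-r(x).$$

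*Proof.* Under (I) this is (4.2). Assume (M), so that $a\ge a_0=f_0'(0)>0$. Let
$$\sigma(y,x)=\inf\{s\ge0:\ e^{s(\Delta+a)}\mathbf 1_y\ge\mathbf 1_x\}.$$
This satisfies the triangle inequality and $\sigma(y,x)\le C|x-y|$. Let $\mu,\mu_R,\nu$ be the limits given by Lemma 3 for $t_{\{y\}}(x)$, $d_R$ and $\sigma$.

We claim $\mu\le\nu$. Choose a constant $s_0$ with $e^{s_0(\Delta+a)}\mathbf 1_x\ge2\cdot\mathbf 1_x$, and fix $z\in\mathbb Z^2$. For small $\alpha=\alpha(z)$, the solution of (1.1) with datum $\alpha\mathbf 1_y$ dominates $\frac\alpha2e^{s(\Delta+a)}\mathbf 1_y$ for $s\le C|z|+s_0+1$. It therefore exceeds $\alpha\mathbf 1_{y+z}$ at some time no later than $\sigma(y,y+z)+s_0+1$.

Iterate along $\mathbb Nz$, use (S1) at both ends, and take expectations. This gives $\mu(z)\le\mathbb E\sigma(0,z)+s_0+1$. Replacing $z$ by $kz$ and letting $k\to\infty$ proves the claim.

By (S3), $b(kz,\{0\})=t_{\{0\}}(kz)$ for $z\neq0$ and large $k$. So $\mu_R(z)\le\mathbb E\,t_{\{0\}}(kz)/k$ when $R\ge k|z|$, and hence $\limsup_R\mu_R\le\mu$. The $\mu_R$ are equi-Lipschitz, so we can fix $R$ with $(1-\varepsilon/2)\mu_R<\nu$ on the unit circle. Then, for a large constant $C_1$,
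$$r(x)=C_1+\sup_y\big[(1-\tfrac\varepsilon2)d_R(y,x)-\sigma(y,x)\big]$$
is finite, stationary and Lipschitz, hence $o(|x|)$.

For $s\le1$ the desired bound is Gaussian. For $s\ge1$, let $\beta=\max_{\square_x}e^{s(\Delta+a)}\mathbf 1_y$. Harnack's inequality and $a\ge a_0$ give
$$\sigma(y,x)\le s+C+\tfrac2{a_0}\log_+(1/\beta).$$
The hypothesis on $s$ gives $\sigma(y,x)\ge s+C_1+\varepsilon|x-y|/(2L)$. Hence $\beta\le e^{-a_0\varepsilon|x-y|/(4L)}$. Since $s\le L|x-y|_1$, the factor $e^{\gamma s}$ is harmless for small $\gamma$. ∎

**The growth system.** Fix $\varepsilon\in(0,\frac1{10})$ and put $\lambda=1/(1+7\varepsilon)\le1-\varepsilon$. Take $R,\gamma,r$ from Lemma 9, and take $\eta<\min(\varepsilon,\varphi(0))$ as in (S4). Let $\ell_0\ge R$ be a large constant depending on these choices.

Let $\ell(x)$ be the least integer $\ell\ge\ell_0$ such that $r\le\varepsilon\ell$ on $B(x,L\ell)$. This field is stationary and $o(|x|)$. Set
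$$\tau(x,S)=b(x,S)\ \text{ if }\operatorname{rad}(x,S)\le2L\ell(x),\qquad\tau(x,S)=\infty\ \text{ otherwise}.$$
Then (G1)–(G3) hold, and $T_A(x)\le T_A(y)+d_R(y,x)$. By (4.1) and Lemma 1, $t_A\le T_A$. The next proposition gives the reverse bound.

**Proposition 10.** *Let $A$ be finite. Let $u$ solve (1.1) with $0\le u(0)\le1$ supported in $\bigcup_{y\in A}\square_y$. Put $s(y)=0$ on $A$, and $s(y)=\inf\{t>0:\max_{\square_y}u(t)\ge\eta\}$ off $A$. Then for every $\bar x$,*
$$s(\bar x)\ge\lambda T_A(\bar x)-C\max\{\ell(y):\ s(y)\le s(\bar x)\}.$$

*Proof.* Write $T=T_A$. Let $x_0$ minimize $s-\lambda T$ on the finite set $\{s\le s(\bar x)\}$. Put $t_0=s(x_0)$ and $\ell=\ell(x_0)$. If $t_0\le\ell$, then (S3) gives $T(x_0)\le C\ell$, and the proposition follows. Suppose instead that $t_1=t_0-\ell>0$. We derive a contradiction.

Let $S=\{T\le T(x_0)-\ell/\lambda\}$ and $Y=\{s\le t_1\}$. For $y\in Y$, minimality of $x_0$ gives
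$$T(y)\le T(x_0)-\ell/\lambda-(t_1-s(y))/\lambda .$$
So $S$ contains every $z$ with $d_R(y,z)\le(t_1-s(y))/\lambda$. Following an optimal $d_R$-path from $y$ to any $x$, we obtain
$$t_S(x)\le\big(d_R(y,x)-(t_1-s(y))/\lambda\big)_++C_R\qquad(y\in Y). \tag{4.3}$$

For $t\in[t_1,t_0]$, define an accelerated front and a linear tail:
$$V(t)=u_S(h(t)),\qquad h(t)=\frac{t-t_1+3\varepsilon\ell}{1-\varepsilon},$$
$$W(t)=\sum_{y\in A}E(t)\mathbf 1_y+M\sum_{y\in Y}\int_{s(y)}^{t_1}E(t-t')\mathbf 1_y\,dt' .$$
By (S4) and Duhamel's formula, $u(t_1)\le W(t_1)$.

*The tail is small wherever $V<1-\eta$.* Let $|x-x_0|\le L\ell$ and $x'\in\square_x$, and suppose $V(t,x')<1-\eta$. Lemma 8 gives $t_S(x)>h(t)-C_\eta$. Since $\varepsilon\ell\ge C_\eta+C_R$, (4.3) yields
$$(1-\varepsilon)d_R(y,x)\ge t-s(y)+2\varepsilon\ell\qquad\text{for all }y\in Y .$$
As $r(x)\le\varepsilon\ell$, Lemma 9 applies to every term of $W(t,x')$. Moreover, every $y\in Y$ has $|x-y|_1\ge2\varepsilon\ell/L$. For large $\ell_0$, therefore,
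$$W(t,x')\le\min\{\eta/4,\ \varepsilon/(MC_\eta)\}. \tag{4.4}$$

*The sum $V+W$ is a supersolution on these squares.* We need
$$f(x',V+W)-f(x',V)\le(a+\gamma)W+\tfrac{\varepsilon}{1-\varepsilon}(\partial_tu_S)(h(t)).$$
If $V\ge1-\eta$, this is (S4). If $V<\eta$, it follows from (S4) and (4.4). In the remaining case, the left side is at most $MW\le\varepsilon/C_\eta$, and Lemma 8(3) applies.

Choose $x^*\in\square_{x_0}$ with $u(t_0,x^*)\ge\eta$. By (S3), $(V+W)(t_0,x^*)\ge\eta/2$. By (4.4), $u_S(h(t_0),x^*)\ge\eta/4$. Note that $h(t_0)\le(1+5\varepsilon)\ell$.

Let $S'=S\cap B(x_0,L(1+5\varepsilon)\ell)$. By (S3) again, $u_{S'}(h(t_0),x^*)\ge\eta/5$. Lemma 8(2) then gives $\tau(x_0,S')\le(1+6\varepsilon)\ell$. Hence
$$T(x_0)\le(1+6\varepsilon)\ell+\max_{S'}T\le T(x_0)-\varepsilon\ell,$$
a contradiction. ∎

**Proof of Theorem A.** Let $v_A^\lambda$ be the limit that Theorem C gives for this growth system. Suppose $(\operatorname{supp}u_n(0))/n\to A$. We claim that, locally uniformly,
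$$\limsup_nu_n(nt,nx)\le\eta\qquad\text{on }\{0\le t<\lambda v_A^\lambda(x)\}. \tag{4.5}$$

By (S3), we may truncate the data to $B(0,Kn)$ with $K$ large. Truncation only increases the discrete arrival times. If $s(\lfloor nx\rfloor)\le nt$, then all $y$ in the error term of Proposition 10 have $|y|=O(n)$, so that error is $o(n)$. This contradicts $t<\lambda v^\lambda_A(x)$ and proves (4.5).

Apply (4.5) to $u_n=u_{A_n}$. Together with $t_A\le T_A$, this gives (3.7). Letting $\varepsilon\to0$ along a sequence, we obtain $H$ with $t_{A_n}^{(n)}\to v_A$ and $v_A^\lambda\to v_A$.

Since $\eta<\varepsilon$, (4.5) now gives the convergence to $0$ in Theorem A. By (S1), $u_n(C)\ge u_{A_n}(0)$ for a constant $C$. Lemma 8(1) then gives the convergence to $1$. ∎

Media that are ergodic under all of $\mathbb R^2$ are covered too. Apply Theorem A to the $\mathbb Z^2$-ergodic components, and note that $H(e)$ is unchanged by any translation of the medium.

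## 5. Proof of Theorem B

It suffices to treat $d=3$. For larger $d$, take $f$ independent of the extra variables.

We build planar walls of heat sources that switch on at a threshold. An intact wall carries a fast front. A wall cut into strips is asymptotically slower, however wide the strips are.

### Step 1: a nonconvex threshold

Let $\Gamma(t,x)=0$ for $t\le0$, and for $t>0$ let
$$\Gamma(t,x)=\int_0^t\frac{e^{-|x|^2/4s}}{(4\pi s)^{3/2}}\,ds\le\frac{e^{-|x|^2/4t}}{4\pi|x|}.$$
For an integer $D\ge1$ put $\Lambda=\{0\}\times\mathbb Z\times D\mathbb Z$. For $\xi\in\{0\}\times\mathbb R^2$ put
$$\Phi(\xi)=\sum_{z\in\Lambda\setminus\{0\}}\Gamma(\xi\cdot z,z).$$
This is the temperature at the origin at time $0$, if each other site $z\in\Lambda$ emits heat from time $\xi\cdot z$ on.

**Lemma 11.** *For some $D$ there are $\xi_\pm$ whose midpoint $\xi_0$ satisfies $\Phi(\xi_0)>\max\Phi(\xi_\pm)$.*

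*Proof.* Let $\xi=(0,p,Ds)$ with $p,s>0$, and write $z=(0,j,Dk)$. The terms with $k=0$ sum to
$$g(p)=\sum_{j\ge1}\Gamma(pj,(0,j,0)).$$
Since $\Gamma(t,x)=D^{-1}\Gamma(t/D^2,x/D)$, the other terms form Riemann sums in $j/D$. By dominated convergence, as $D\to\infty$ their total tends to
$$\Psi(s)=\sum_{k\ge1}\int_0^{sk}\frac{e^{-k^2/4t}}{4\pi t}\,dt .$$
Moreover,
$$\Psi'(s)=\frac1{4\pi s\,(e^{1/(4s)}-1)}\longrightarrow\frac1\pi\qquad\text{as }s\to\infty .$$

The function $g$ is continuous, strictly increasing, and $O(\log p)$ at infinity, so it is not convex. Choose $p_\pm$ whose midpoint $p_0$ satisfies $g(p_0)>\frac12(g(p_+)+g(p_-))$. Put $s_\pm=s\mp\frac\pi2(g(p_+)-g(p_-))$. As $s\to\infty$,
$$g(p_\pm)+\Psi(s_\pm)=\tfrac12\big(g(p_+)+g(p_-)\big)+\Psi(s)+o(1).$$
Fix $s$ large, then $D$ large, and take $\xi_\pm=(0,p_\pm,Ds_\pm)$. ∎

Fix $\max\Phi(\xi_\pm)<\alpha_-<\alpha_+<\Phi(\xi_0)$. Put $\nu=(\xi_+-\xi_-)/2\neq0$, $N=\max|\xi_\pm|$ and $\kappa=1/(2|\xi_0|^2)$.

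There are $\lambda\in(0,1)$ and a finite set $Y\subset\Lambda\cap\{\xi_0\cdot z>0\}$ such that, for all small $r$,
$$\sum_{z\in Y}\ \inf_{|z'-z|\le2r}\Gamma(\lambda\xi_0\cdot z,z')\ge\alpha_+ . \tag{5.1}$$

Let $\Gamma^*(t,z)=e^{\delta t}\sup_{|z'-z|\le2r}\Gamma(t,z')$. Uniformly for small $\delta$ and $r$, we have $\Gamma^*(N|z|,z)\le Ce^{-|z|/C}$ when $|z|\ge1$. Choose an integer $m$ large, and then $\delta\le\kappa/2$ and $r$ small, so that for both signs
$$\sum_{z\in\Lambda,\ 0<|z|\le m}\Gamma^*(\xi_\pm\cdot z,z)+\sum_{z\in\mathbb Z^3,\ |z|>m}\Gamma^*(N|z|,z)<\alpha_- . \tag{5.2}$$

### Step 2: the medium

Let $q\ge0$ be smooth, supported in $B(0,r)$, with integral $1$. Choose $\eta>0$ so small that $\eta\alpha_+<\frac12$ and $\eta|Y|\sup(-\Delta)^{-1}q\le\frac12$.

Let $b:[0,1]\to[0,1]$ be smooth, equal to $0$ on $[0,\eta\alpha_-]\cup\{1\}$, equal to $1$ on $[\eta\alpha_+,\frac12]$, and nonincreasing on $[\frac12,1]$.

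For (M), let $f_*(u)=u(1-u)$. For (I), let $f_*$ be smooth with $0\le f_*\le u$, vanishing exactly on $[0,\eta\alpha_-]\cup\{1\}$, and nonincreasing near $1$. For every $\mathcal P\subset\mathbb Z^3$, the reaction
$$f(x,u)=\delta f_*(u)+\eta\,b(u)\sum_{P\in\mathcal P}q(x-P)$$
satisfies (M) or (I) respectively, with $f_0=\delta f_*$ and uniform constants.

Choose inductively a probability vector $(\beta_k)_{k\ge1}$ and integers $n_k,L_k$ such that $L_k$ divides $L_{k+1}$ and, with $n_k'=kL_k$,
$$n_k\ge k^3/\beta_k,\qquad L_k\ge k^3n_k,\qquad\sum_{j>k}\beta_j\le\frac1{k^3n_k'}\qquad(k\ge2).$$

The *walls* are the sets $(i(m+1),0,0)+\Lambda$ for $i\in\mathbb Z$. Give them independent *levels*, equal to $k$ with probability $\beta_k$. Independently, choose uniform phases $\phi_k\in\mathbb R/L_k\mathbb Z$ with $\phi_{k+1}\equiv\phi_k \pmod{L_k}$. A site $P$ on a wall of level $k$ belongs to $\mathcal P$ exactly when
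$$\operatorname{dist}(\nu\cdot P+\phi_k,\ L_k\mathbb Z)>m|\nu| .$$

Finally, translate the configuration by an independent uniform vector in a fundamental cell of $(m+1)\mathbb Z\times\mathbb Z\times D\mathbb Z$. The resulting law is translation invariant. This bounded shift changes only constants below, so we omit it.

By the Borel–Cantelli lemma, almost surely the following hold for all large $k$:

- **(a)** Some wall of level $k$ lies within distance $n_k/k$ of the origin, and all its sites in $B(0,kn_k)$ belong to $\mathcal P$.
- **(b)** No wall of level greater than $k$ meets $B(0,kn_k')$.

Indeed, the failure probabilities are $O(k^{-2})$.

Let $u(0)=\mathbf 1_{\{\xi_0\cdot x\le0\}}$, put $x_n=n\xi_0/|\xi_0|^2$, and fix $\lambda'\in(\lambda,1)$.

### Step 3: the front is slow at scale $n=n_k'$

Delete all walls of level greater than $k$. By (b) and (S3), this changes $u(\lambda'n,x_n)$ by $o(1)$. Choose a real representative of $\phi_k$, and define
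$$T(x)=\xi_0\cdot x+\operatorname{dist}(\nu\cdot x+\phi_k,\,2L_k\mathbb Z)-L_k-C_0 .$$
This function is $N$-Lipschitz, and
$$\xi_0\cdot x-L_k-C_0\le T(x)\le\xi_0\cdot x-C_0 .$$
Its kinks lie in the cuts of every remaining wall. So for each remaining $P\in\mathcal P$, $T$ is affine on $B(P,m)$, with gradient $\xi_+$ or $\xi_-$. Put
$$\bar u(t,x)=e^{-\kappa(\xi_0\cdot x-t)}+\eta\sum_{P}\int_0^{(t-T(P))_+}e^{\delta s}\,(e^{s\Delta}q)(x-P)\,ds .$$

Suppose $x\in B(P,r)$ and $t\le T(P)$. Then the second term is at most
$$\eta\sum_{P'\ne P}\Gamma^*\big(T(P)-T(P'),\,P-P'\big).$$
Sites within distance $m$ of $P$ lie on the same wall. So (5.2) gives $\bar u(t,x)<\eta\alpha_-$, provided $C_0$ is a large constant independent of $k$.

Thus $b(\bar u)=0$ on $B(P,r)$ until time $T(P)$, and
$$\bar u_t-\Delta\bar u\ \ge\ \delta\bar u+\eta\sum_Pq(x-P)\mathbf 1_{\{t>T(P)\}}\ \ge\ f(x,\bar u).$$
Hence $u\le\bar u$. If $t\le T(x)-s$, only sites with $|x-P|\ge s/N$ contribute to $\bar u(t,x)$, and so $\bar u(t,x)\le Ce^{-s/C}$. Since $T(x_n)=n-o(n)$, we conclude that
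$$u(\lambda'n_k',x_{n_k'})\to0 .$$

### Step 4: the front is fast at scale $n=n_k$

Take the wall from (a), and let $C_1=\max_{z\in Y}\xi_0\cdot z$. We claim there is a constant $t_0\ge C_1$ such that
$$u(t,\cdot)\ge\eta\alpha_+\ \text{ on }B(P,r)\qquad\text{for all }t\ge\lambda\xi_0\cdot P+t_0, \tag{5.3}$$
for the sites $P$ of this wall with $\xi_0\cdot P\ge-C_1$ and $|P|=O(n)$.

When $\xi_0\cdot P\le0$, this follows from (S1). For the other sites, we deduce (5.3) at $P$ from (5.3) at the sites $P-z$, $z\in Y$. This induction has $O(n)$ steps of bounded length, so it stays in $B(0,kn)$.

Fix $t^*\ge\lambda\xi_0\cdot P+t_0$. Let $V$ solve the heat equation with zero datum and source
$$\eta\sum_{z\in Y}q(x-P+z)\,\mathbf 1_{\{t>t^*-\lambda\xi_0\cdot z\}} .$$
Then $V\le\frac12$. Wherever $V>u$ and the source is active, the induction hypothesis gives $\eta\alpha_+\le u<\frac12$, so $b(u)=1$. Thus $V-u$ is a subsolution of the heat equation on $\{V>u\}$, and $V\le u$. By (5.1), $u(t^*)\ge\eta\alpha_+$ on $B(P,r)$. This proves (5.3).

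Fix $\theta\in(\eta\alpha_-,\eta\alpha_+)$. Brownian motion almost surely hits $\Lambda+B(0,r)$, because its projection to $\mathbb R^3/\Lambda$ is recurrent. So, starting in $B(0,R_\theta)$, it hits a fixed finite family of these balls within a fixed time with probability greater than $\theta/(\eta\alpha_+)$.

Since $u$ is a supersolution of the heat equation, (5.3) implies that $u\ge\theta$ at time $\lambda n+O(1)$ on a ball of radius $R_\theta$ within distance $O(n/k)$ of $x_n$. By (S1),
$$u(\lambda'n_k,x_{n_k})\to1 .$$

Steps 3 and 4 give the conclusion of Theorem B with $e=\xi_0/|\xi_0|$, $c_1=1/|\xi_0|$ and $c_2=c_1/\lambda$. It holds almost surely under a stationary law on a compact metric space of reactions. It therefore holds almost surely under almost every ergodic component of that law. Any such component is the required medium. ∎
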